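# Sharp small-data thresholds for the nonlinear half-wave equation, and the Glassey conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Hidano–Wang well-posedness theorem for the nonlinear half-wave equation from $s<p$ to the optimal range $s<p+\frac12$. In every dimension $n\ne5$ we determine the threshold power for the global existence of small strong solutions, without symmetry. In particular, the Glassey conjecture holds for non-radial data in dimension four. For $C^1$ solutions it fails in every dimension $n\ge5$.

## 1. Introduction

Let $n\ge2$, $p>1$, $D=\sqrt{-\Delta}$ and $U(t)=e^{-itD}$. Put
$$s_c=\frac n2-\frac1{p-1},\qquad p_G=1+\frac2{n-1}.$$
We study
$$i\partial_tu-Du=F(u),\qquad u(0)=u_0,\tag{1}$$
where $F$ has degree $p$. For $F(u)=i|\operatorname{Re}u|^p$, the substitution $u=v_t-iDv$ makes (1) equivalent to the real wave equation
$$\Box v=|v_t|^p.\tag{2}$$

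### Previous results

For non-algebraic $F$, the best results I know are the following.

- Hidano and Wang [HW, Theorem 1.1] proved local well-posedness of (1) in $H^s$ for $s\ge s_c$ and $\max(\frac{n-1}2,\frac{n+1}4)<s<p$. They proved small-data scattering when $p>3$ ($p>5$ if $n=2$) and $s_c<p$. For $n\ge8$ this means $p>\frac14\big(n+2+\sqrt{(n+2)(n-6)}\big)$.
- For small radial data they proved global existence when $p_G<p<1+\frac2{n-2}$ [HW, Theorem 1.3]. They expected an extension to $p>\max(p_G,s_c)$.
- Glassey conjectured that (2) has global small solutions exactly when $p>p_G$. Blow-up for $p\le p_G$ is known in all dimensions (Zhou [Z]; see also [HW, §6]). Existence is known for $n=2,3$ [HT, T], and for radial data with $p_G<p<1+\frac2{n-2}$ [HWY]. The non-radial problem for $n\ge4$ is recorded as open in [DW]; see also [DLW].
- Pineau and Taylor [PT] found sharp upper Sobolev thresholds for Schrödinger and heat equations with rough powers. They conjectured that $\||f|^{p-1}f\|_{W^{s,q}}\lesssim\|f\|_\infty^{p-1}\|f\|_{W^{s,q}}$ for complex $f$ and $s<p+1/q$, and proved a slightly weaker estimate. Lemma 4 below proves this inequality for $q=2$.

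### New results

Call $F$ *admissible* if it is a finite sum of maps $G\circ L$, where $L:\mathbb C\to\mathbb R^k$ is real linear, $G(0)=0$, and $G\in C^\infty(\mathbb R^k\setminus0)$ satisfies $|\partial^\nu G(z)|\le C_\nu|z|^{p-|\nu|}$ for all $\nu$. This class is narrower than the Hölder class of [HW]. It contains their model nonlinearities $\lambda|u|^{p-1}u$, $\lambda|u|^p$ and $i|\operatorname{Re}u|^p$.

**Theorem 1.** *Let $F$ be admissible, $s\ge s_c$, and $\max(\frac{n-1}2,\frac{n+1}4)<s<p+\frac12$. For $u_0\in H^s$ there are $T>0$, $q\ge p-1$ and a unique solution $u\in C([0,T];H^s)\cap L^q(0,T;L^\infty)$ of (1). Regularity in $H^{s_1}$ persists for $s<s_1<p+\frac12$. If $p>3$ ($p>5$ when $n=2$) and $\|u_0\|_{\dot H^{s_c}}$ is small, then $u$ is global and scatters in $H^s$.*

*For $F=i|\operatorname{Re}u|^p$ with $p\notin2\mathbb N$, persistence fails at $s_1=p+\frac12$.*

Let $\Delta_\omega$ be the spherical Laplacian, and set
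$$\|f\|_{Y^s}=\|f\|_{H^s}+\|(1-\Delta_\omega)^{s/2}f\|_{L^2}.$$

**Theorem 2.** *Let $F$ be admissible, $p>p_G$ and $s<p+\frac12$. Assume one of the following:*

- *(a) $s>n/2$ and $X=Y^s$;*
- *(b) $n\ge4$, $p\le3$, $s>\max(\frac{n-1}2,\frac12+\frac1{p-1})$ and $X=Y^s$;*
- *(c) $s_c<s\le\frac{n-1}2$ and $X=H^s_{\rm rad}$.*

*Then each sufficiently small $u_0\in X$ gives a global solution $u\in C([0,\infty);X)$ that scatters in $X$.*

A *strong solution* on $[0,T]$ is a solution of the Duhamel equation in $C([0,T];L^2)\cap L^q(0,T;L^\infty)$ for some $q>p-1$. Strong solutions are unique, by Gronwall's inequality. The solutions of [HW, Theorem 1.1] with $s>s_c$ are strong. Define
$$p_*(n)=\begin{cases}p_G,&n=2,3,4,\\[2pt] \frac{1+\sqrt5}2,&n=5,\\[2pt] \frac{n-2}2,&n=6,7,\\[2pt] \frac14\big(n+1+\sqrt{(n+1)(n-7)}\big),&n\ge8.\end{cases}$$

**Theorem 3.**

1. *Let $F$ be admissible and $p>p_*(n)$. Every $u_0$ that is small in $Y^n$ gives a global strong solution, which scatters. If $p>\max(p_G,\frac{n-1}2)$, the solution is bounded and continuous.*
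2. *Let $n\ge6$, $1<p<p_*(n)$ and $p\notin2\mathbb N$. There are $T_0<\infty$ and data for (2), tending to zero in $C_c^\infty$, that have no strong solution on $[0,T_0]$.*
3. *Let $1<p<\frac{n-1}2$ and $p\notin2\mathbb N$. There are $T_0<\infty$ and radial data for (2), tending to zero in $C_c^\infty$, that have no solution on $[0,T_0]$ with $v_t$ locally bounded.*

The corresponding data $u_0$ in parts 2 and 3 tend to zero in every $Y^k$. Combined with the known blow-up for $p\le p_G$, the theorem shows that $p_*(n)$ is optimal for all $n\ne5$. It also shows that the threshold for global $C^1$ solutions of (2) is $\max(p_G,\frac{n-1}2)$ in every dimension. Thus **the Glassey conjecture for $C^1$ solutions is true if and only if $n\le4$.**

I do not settle the new endpoints, or the existence of global strong solutions for $n=5$ and $\frac32<p\le\frac{1+\sqrt5}2$. Parts 2 and 3 do not exclude weaker solutions. Indeed, Theorem 2(c) provides global unbounded solutions for some of the data in part 3.

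## 2. The chain rule

**Lemma 4.** *Let $F$ be admissible, $0\le s<p+\frac12$, and $X=H^s$ or $Y^s$. Then*
$$\|F(f)\|_X\lesssim\|f\|_\infty^{p-1}\|f\|_X.\tag{3}$$

The extra half derivative for $f\mapsto|f|$ goes back to Bourdaud–Meyer [BM] and Oswald [O]. Piecewise polynomial approximation is used for such estimates in [O, PT].

*Proof.* It suffices to treat $G(f)$, with $f$ valued in $\mathbb R^k$ and $s>0$. We first work on $\mathbb R$. Put $M=\|f\|_\infty$, and fix integers $m>s$ and $N\ge p+1$. Let $\mathcal I_j$ consist of the intervals $[i2^{-j},(i+2)2^{-j}]$, $i\in\mathbb Z$, and put
$$E_j^m(f)^2=\sum_{I\in\mathcal I_j}\inf_{\deg P\le m}\|f-P\|_{L^2(I)}^2.$$
We use the standard characterization (see [DP])
$$\|f\|_{H^s}^2\simeq\|f\|_2^2+\sum_{j\ge0}2^{2js}E_j^m(f)^2.$$

Let $a_I(g)=|I|^{-1/2}\|g\|_{L^2(I)}$ and $b_I(g)=a_I(g-g_I)$, where $g_I$ is the mean of $g$ on $I$. Define
$$\phi_I(g)=b_I(g)^Na_I(g)^{p-N},\qquad \Phi_j^2=\sum_{I\in\mathcal I_j}|I|\,\phi_I(f)^2,$$
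with $\phi_I(0)=0$. On $0\le b\le a$, the gradient of $b^Na^{p-N}$ is $O(a^{p-1})$. Hence
$$|\phi_I(g)-\phi_I(\tilde g)|\lesssim\big(a_I(g)+a_I(\tilde g)\big)^{p-1}a_I(g-\tilde g).\tag{4}$$
Let $P_I$ be the $L^2(I)$ projection of $f$ onto polynomials of degree at most $m$. Then $|P_I|\lesssim M$ on $I$. Below, $P$ is any polynomial of degree at most $m$, and $c>0$ is small.

*Step 1.* On $I$, the function $G(P)$ is within $C\phi_I(P)$ of a polynomial of degree at most $mN$. If $b_I(P)\ge ca_I(P)$, use the zero polynomial. Otherwise, expand $G$ to order $N-1$ about the mean of $P$. Taking $P=P_I$ and using (4) gives
$$E_j^{mN}(G(f))\lesssim M^{p-1}E_j^m(f)+\Phi_j.\tag{5}$$

*Step 2.* Let $J\in\mathcal I_j$, $l\ge1$ and $\theta=2^{-l}$. We claim that
$$\sum_{I\in\mathcal I_{j+l},\ I\subset J}\phi_I(P)^2\le C\theta^{2p}\phi_J(P)^2,\tag{6}$$
with $C$ independent of $l$. We always have $b_I\lesssim\theta b_J$. If $b_J\le ca_J$, then $a_I\simeq a_J$, and the sum is $O(\theta^{2N-1}\phi_J^2)$.

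Otherwise $\phi_J\simeq b_J^p$, and $\phi_I\lesssim(\theta b_J)^p\,b_I/a_I$. Let $Z$ be the set of complex roots of the nonzero components of $P$. It has at most $km$ points, and $|P'(x)|\le m|P(x)|/\operatorname{dist}(x,Z)$. Poincaré's inequality gives
$$b_I/a_I\lesssim\min\big(1,\,|I|/\operatorname{dist}(I,Z)\big).$$
The squares of these numbers have bounded sum, which proves (6).

*Step 3.* Each $I\in\mathcal I_{j+l}$ lies in some $J\in\mathcal I_j$. Apply (6) to $P_J$, and use (4) on both $I$ and $J$. Since $|I|=\theta|J|$,
$$\Phi_{j+l}\le C\theta^{p+1/2}\Phi_j+CM^{p-1}E_j^m(f).$$
Fix $l$ with $C\theta^{p+1/2-s}\le\frac12$. Multiply by $2^{(j+l)s}$, take the $\ell^2$ norm over $0\le j\le j_0$, and absorb. Since $\Phi_j\lesssim M^{p-1}\|f\|_2$ for the first $l$ terms, letting $j_0\to\infty$ gives
$$\|2^{js}\Phi_j\|_{\ell^2}\lesssim M^{p-1}\|f\|_{H^s}.$$
With (5), this proves (3) on $\mathbb R$. A cutoff gives it on the circle.

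*Step 4.* Let $Z$ now denote $\partial_j$ or $\Omega_{jk}=x_j\partial_k-x_k\partial_j$. Integrating the one-dimensional estimate over the orbits of $Z$ gives (3) for the norm $\|(1-Z^2)^{s/2}f\|_2$. The sum of these norms over the $\partial_j$ is equivalent to the $H^s$ norm.

The sum over the $\Omega_{jk}$ is equivalent to the angular norm. Indeed, each $\Omega_{jk}$ preserves the eigenspaces of $-\Delta_\omega=-\sum\Omega_{jk}^2$. On the eigenspace with eigenvalue $\Lambda^2>0$, the spectrum of $i\Omega_{jk}$ lies in $[-\Lambda,\Lambda]$. This gives one inequality. The other follows from $y^2\le\varepsilon\Lambda^2+C_\varepsilon\Lambda^{2-2s}|y|^{2s}$ for $|y|\le\Lambda$. ∎

For $\mu\ge1$, put $\|f\|_{(\mu)}=\|\min(\mu,\langle\xi\rangle^s)\hat f\|_2$. This norm is equivalent to $\|Sf\|_{H^s}+\mu\|f-Sf\|_2$, where $S$ is a smooth cutoff to frequencies $\lesssim\mu^{1/s}$. Write $F(f)=F(Sf)+(F(f)-F(Sf))$. Then, uniformly in $\mu$,
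$$\|F(f)\|_{(\mu)}\lesssim\|f\|_\infty^{p-1}\|f\|_{(\mu)}\qquad(f\in L^2\cap L^\infty).\tag{7}$$

**Proof of Theorem 1, except its last sentence.** Scaling turns (3) into the same inequality for $\dot H^s$. Choose a finite $q\ge p-1$ with $q>\max(2,\frac4{n-1})$ and $\frac n2-\frac1q\le s$. If $s>s_c$, take $q>p-1$. By [HW, Lemma 3.1] and Lemma 4,
$$\|U(t)f\|_{L^qL^\infty}\lesssim\|f\|_{\dot H^{n/2-1/q}},\qquad \|F(u)\|_{L^1_TH^s}\lesssim T^{1-\frac{p-1}q}\|u\|_{L^q_TL^\infty}^{p-1}\|u\|_{L^\infty_TH^s},$$
and likewise with $\dot H^s$ in place of $H^s$.

These estimates and the elementary $L^2$ difference bound are the only inputs to the contraction argument of [HW, §4]. That argument therefore gives the local solution. For small $\|u_0\|_{\dot H^{s_c}}$, it gives a global solution in $L^{p-1}_tL^\infty_x$. Persistence follows from (7) and Gronwall's inequality, on letting $\mu\to\infty$. In the global case $F(u)\in L^1_tH^s$, so $u$ scatters. ∎

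## 3. Linear estimates

Let $\sum_R\chi_R=1$ be a smooth radial dyadic partition of unity, with $\chi_R$ supported where $|x|\simeq R$. Let $\tilde\chi_R$ be similar cutoffs equal to $1$ on $\operatorname{supp}\chi_R$. In case (c) of Theorem 2, $R$ ranges over $2^{\mathbb Z}$. In cases (a) and (b), $R\ge1$, and the cutoffs with $R=1$ are supported in balls.

**Lemma 5.** *Let $X$ be as in Theorem 2 and $2\le q\le\infty$. Then*
$$\|\tilde\chi_RU(t)f\|_{L^qX}\lesssim R^{1/q}\|f\|_X,\qquad \Big\|\int U(-t)\chi_Rg(t)\,dt\Big\|_X\lesssim R^{1/q}\|g\|_{L^{q'}X}.$$

*Proof.* For $\chi\in C_c^\infty$, the local energy estimate [HW, Lemma 3.3] and unitarity give
$$\|\chi(\cdot/R)U(t)f\|_{L^qE}\lesssim R^{1/q}\|f\|_E\tag{8}$$
with $E=L^2$. For radial $\chi$, (8) extends to angular Sobolev spaces of every real order, by commutation. For $R\ge1$ it extends to every $H^\sigma$: use Leibniz's rule for $\sigma\in\mathbb Z$, and interpolate.

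It also holds for $E=\dot H^\sigma$, $|\sigma|\le\frac{n-1}2$, and all $R>0$. By scaling, take $R=1$. If $\sigma<0$, the $\dot H^\sigma$ and $H^\sigma$ norms are equivalent on distributions with fixed compact support, and $\|f\|_{H^\sigma}\le\|f\|_{\dot H^\sigma}$. If $\sigma\ge0$, only frequencies $|\xi|\le1$ remain to be treated. For these, Bernstein's inequality and Plancherel's theorem in $t$ give
$$\sup_x\|\partial_x^\nu U(t)f(x)\|_{L^2_t\cap L^\infty_t}\lesssim\|f\|_{\dot H^{(n-1)/2}}\le\|f\|_{\dot H^\sigma}.$$

Each of these three families of spaces is closed under duality, and the norm of $X$ is a sum of their norms. Both estimates follow. ∎

**Lemma 6.** *In each case of Theorem 2 there are $m\ge2$, $q\in(2,\infty]$ and $\gamma_R>0$ such that*
$$\frac2q+\frac{p-1}m=1,\qquad\sum_RR\gamma_R^{p-1}<\infty,\qquad\|\tilde\chi_RU(t)f\|_{L^mL^\infty}\lesssim R^{1/m}\gamma_R\|f\|_X.$$

Combining spatial decay with local energy follows Keel, Smith and Sogge [KSS]. Case (b) also uses the improved Strichartz estimate of Klainerman and Tataru [KT], together with angular localization in the spirit of Sterbenz [S].

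*Proof.* **Case (a).** Sobolev embedding on $\mathbb R\times S^{n-1}$ (on $\mathbb R^n$ if $R=1$) gives
$$\|g\|_\infty\lesssim R^{-(n-1)/2}\|g\|_{Y^s}\qquad(s>n/2,\ \operatorname{supp}g\subset\operatorname{supp}\tilde\chi_R).\tag{9}$$
Take $m=q=p+1$ and $\gamma_R=R^{-(n-1)/2}$, and apply Lemma 5. The sum converges because $p>p_G$.

**Case (c).** Here $\frac12<s<\frac n2$. The radial Sobolev inequalities give $\|g\|_\infty\lesssim\gamma_R\|g\|_{H^s}$ for $g$ supported where $|x|\simeq R$, with $\gamma_R=\min(R^{s-n/2},R^{-(n-1)/2})$. Again take $m=q=p+1$. The sum over $R<1$ converges because $s>s_c$.

**Case (b).** Take $m=2$ and $q=4/(3-p)$. Since $p>p_G$, we may lower $s$ so that $s<n/2$ while keeping the hypothesis. It suffices to prove that, for small $\varepsilon>0$,
$$\|\tilde\chi_RU(t)f\|_{L^2L^\infty}\lesssim R^{1-s+C\varepsilon}\|f\|_{Y^s}.\tag{10}$$
Then $\gamma_R=R^{1/2-s+C\varepsilon}$ works, because $(s-\frac12)(p-1)>1$.

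Write $f=\sum_Nf_N$ over dyadic $N\ge1$, where $f_N$ has frequency and spherical harmonic degree at most $N$, and $\|f_N\|_2\lesssim N^{-s}\|f\|_{Y^s}$. For such a piece $g$, normalized by $\|g\|_2=1$, we claim
$$\|\tilde\chi_RU(t)g\|_{L^2L^\infty}\lesssim\begin{cases}R^{1-n/2}N^{n/2+\varepsilon},&N\le R,\\ N\,(N^{1+\varepsilon}/R)^{(n-3)/2},&N>R.\end{cases}\tag{11}$$
Summing (11) gives (10). The first line follows from (9) and (8).

For the second line, suppose first that $\hat h$ is supported where $|\xi|\simeq\lambda$ and $\xi/|\xi|$ lies in a cap of radius $\theta\lesssim1$. Then
$$\|U(t)h\|_{L^2L^\infty}\lesssim\lambda^{(n-1)/2}\theta^{(n-3)/2}\|h\|_2.\tag{12}$$
Indeed, stationary phase bounds the $TT^*$ kernel by $\lambda^n\theta^{n-1}(1+\lambda\theta^2|t|)^{-(n-1)/2}$, which is integrable in $t$ for $n\ge4$.

Split $g$ into dyadic frequency pieces $g_\lambda$, $\lambda\le N$, and put $\theta=N^{1+\varepsilon}/(\lambda R)$. It suffices to bound the contribution of $g_\lambda$ by
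$$\lambda^{(n-1)/2}\theta^{(n-3)/2}=\lambda\,(N^{1+\varepsilon}/R)^{(n-3)/2}.$$
For $\theta\ge1$ this follows from (12) with caps of unit size.

If $\theta<1$, then $\lambda\ge1$ and $\theta^{-1}\le R<N$. Split $g_\lambda=\sum_\kappa g_\kappa$ smoothly over caps $\kappa$ of radius $\theta$. For each $x$, only $O(1)$ caps lie within $C\theta$ of $\pm x/|x|$. Their contribution is at most $C(\sum_\kappa\|U(t)g_\kappa\|_\infty^2)^{1/2}$, which satisfies the required bound by (12).

For any other cap, write $U(t)g_\kappa(x)$ in polar frequency coordinates and consider
$$\int_{S^{n-1}}e^{i\rho x\cdot\omega}\hat g_\kappa(\rho\omega)\,d\omega.$$
The spherical gradient of the phase is $\gtrsim\lambda R\theta=N^{1+\varepsilon}$. In an integration by parts, each derivative costs $O(N+\theta^{-1})=O(N)$ in $L^2(S^{n-1})$. So each integration by parts gains $N^{-\varepsilon}$.

Plancherel's theorem in $t$ now gives $\|\partial_x^\nu U(t)g_\kappa(x)\|_{L^2_t}\lesssim N^{-K}$ for all $\nu$ and $K$. Since $R\theta\ge1$, this holds on a ball of fixed radius around each such $x$. Apply Sobolev embedding on $O(R^n)$ such balls and sum over the $O(N^{n-1})$ caps. The total is negligible, which proves (11). ∎

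## 4. Global existence

**Proof of Theorem 2.** With the exponents of Lemma 6, put
$$\|u\|_S=\|u\|_{L^\infty X}+\sup_RR^{-1/q}\|\tilde\chi_Ru\|_{L^qX}+\sup_RR^{-1/m}\gamma_R^{-1}\|\tilde\chi_Ru\|_{L^mL^\infty}.$$
Let $S_0$ be the norm given by the first two terms, with $L^2$ in place of $X$. Lemmas 5 and 6 give $\|U(t)u_0\|_S\lesssim\|u_0\|_X$.

Put $\mathcal Dg=\int_0^tU(t-t')g(t')\,dt'$. The Christ–Kiselev lemma [CK] says that an operator bounded from $L^{q_1}_t$ to $L^{q_2}_t$, with Banach-space values and $q_1<q_2$, remains bounded when its kernel is restricted to $t'<t$. Since $q'<2\le\min(q,m)$, we obtain
$$\|\mathcal D(\chi_Rg)\|_S\lesssim R^{1/q}\|g\|_{L^{q'}X}.$$

Now $F(u)=\sum_R\chi_RF(\tilde\chi_Ru)$ and $\frac1{q'}=\frac{p-1}m+\frac1q$. Lemma 4 and Hölder's inequality give
$$\|\mathcal DF(u)\|_S\lesssim\sum_RR^{1/q}\|\tilde\chi_Ru\|_{L^mL^\infty}^{p-1}\|\tilde\chi_Ru\|_{L^qX}\lesssim\sum_RR\gamma_R^{p-1}\|u\|_S^p\lesssim\|u\|_S^p.$$
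The pointwise difference bound for $F$ similarly gives
$$\|\mathcal D(F(u)-F(\tilde u))\|_{S_0}\lesssim(\|u\|_S+\|\tilde u\|_S)^{p-1}\|u-\tilde u\|_{S_0}.$$
Closed balls of $S$ are complete in the $S_0$ metric, by lower semicontinuity. Hence $u\mapsto U(t)u_0-i\mathcal DF(u)$ has a unique fixed point in a small ball.

Since $q'<\infty$, Lemma 5 shows that each $U(-t)\mathcal D(\chi_RF(u))$ is continuous in $X$ and converges as $t\to\infty$. The series in $R$ converges uniformly. This proves continuity and scattering. ∎

*Remark.* Cases (a) and (b) also cover $\Box v=c_1|v_t|^p+c_2|\nabla v|^p$. Apply the same proof to the vector $(u,\nabla D^{-1}u)$. The Riesz transforms commute with $U(t)$, and they are bounded on $Y^s$ because they change spherical harmonic degree by one.

**Proof of Theorem 3(1).** If $p>\max(p_G,\frac{n-1}2)$, use Theorem 2(a). This covers $n\le4$ and the claim about boundedness. For (2) it gives $\partial v\in C_tH^s$ with $s>n/2$, so $v\in C^1$.

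If $5\le n\le7$ and $p_*(n)<p\le3$, then $p>\frac{n-2}2$ and $p(p-1)>1$. So Theorem 2(b) applies for some $s$. Its solution lies in $L^2_tL^\infty_x$, and hence $F(u)\in L^1_{\rm loc}H^s$. Since $s>\frac{n-1}2$, the Strichartz estimate gives $u\in L^q_{\rm loc}L^\infty$ for some $q>2\ge p-1$.

If $n\ge5$ and $p>\max(3,p_*(n))$, then $p+\frac1{p-1}>\frac{n-1}2$. This says that $s_c<p+\frac12$, so Theorem 1 applies with $s$ slightly above $s_c$. ∎

For small smooth radial data, Theorems 1 and 2 give global existence whenever $p>p_G$ and $s_c<p+\frac12$. This includes the whole range expected in [HW].

## 5. Nonexistence

We arrange that $v_t$ vanishes along part of an incoming light cone. The nonlinearity then creates a singularity of order $p$, which focuses at the vertex. A positivity argument shows that later interactions cannot cancel it. Loss of regularity at zeros of the solution was used for other equations in [CDW, PT].

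We work in dimension $d\ge2$ with
$$\Box v=\delta|v_t|^p.\tag{13}$$
Multiplication by $\delta^{1/(p-1)}$ turns solutions of (13) into solutions of (2). Put
$$a=\frac{d-1}2,\qquad w=v_t,\qquad k=\lceil p\rceil-1,\qquad\alpha=\tfrac12\min(p-1,1).$$
Finite-energy solutions with $v_t\in L^{p-1}_tL^\infty_x$ are unique in backward cones, by the energy inequality and Gronwall's inequality. We call this *local uniqueness*.

### 5.1. The data

**Lemma 7.** *There are $T>6$ and, for all small $\delta>0$, radial data $(f_\delta,g_\delta)$, bounded in $C_c^\infty(\mathbb R^d)$, with the following properties.*

- *$g_\delta\ge\frac18$ on $|x|\le T+2$.*
- *Equation (13) has a radial $C^2$ solution in the domain of determinacy of $T-6\le r\le T+2$.*
- *This solution satisfies $w=0$ and $w_r\ne0$ on the segment $r=T-t$, $2\le t\le\frac52$.*

*Proof.* Use the coordinates $\xi=t+r-(T-2)$ and $\eta=t-r+(T-2)$ on $[-4,4]^2$. With $w_\pm=v_t\pm v_r$, the radial equation is equivalent to
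$$\partial_\eta w_+=\partial_\xi w_-=H:=\frac a{2r}(w_+-w_-)+\frac\delta2|w|^p,\qquad w=\frac{w_++w_-}2.$$
Fix a smooth $\zeta\ge0$ with $\zeta=4$ for $\eta\le1$ and $\zeta=0$ for $\eta\ge2$. Let $\mathcal E$ be a Seeley extension operator from $[2,3]$ to $[-4,4]$. It is linear and bounded on $C^{1,\alpha}$ and on every $C^j$. Consider the following system for $(w_+,w_-,g)$:
$$w_+=2-\xi+\int_1^\eta H(\xi,\eta')\,d\eta',\qquad w_-=\zeta(\eta)+\mathcal Eg(\eta)+\int_1^\xi H(\xi',\eta)\,d\xi',$$
$$g(\eta)=-\int_1^\eta H(2,\eta')\,d\eta'-\int_1^2H(\xi',\eta)\,d\xi'\qquad(2\le\eta\le3).$$
On bounded subsets of $C^{1,\alpha}$, both the $C^{1,\alpha}$ norm of $H$ and its Lipschitz constant in $C^0$ are $O(T^{-1}+\delta)$. Fix $T$ large. Contraction in the $C^0$ metric on a $C^{1,\alpha}$ ball gives a solution close to $(2-\xi,\zeta,0)$ in $C^{1,\alpha}$.

By the choice of $g$, we have $w(2,\eta)=0$ for $2\le\eta\le3$. On this segment $w_r=w_\xi$ is close to $-\frac12$. It remains to prove that the data are smooth.

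*The function $g$ is smooth.* For $2\le\eta\le3$, the function $w(\cdot,\eta)$ lies in
$$\mathcal O=\{z\in C^1[1,2]:z(2)=0,\ \|z'+\tfrac12\|_\infty<\tfrac14\}.$$
Each $z\in\mathcal O$ equals $(2-\xi)b$, where $b\in C^0$ depends linearly and boundedly on $z$, and $\frac14<b<\frac34$. We have
$$z^p=(2-\xi)^pb^p,\qquad (z^p)'=p(2-\xi)^{p-1}b^{p-1}z'.$$
Hence $z\mapsto z^p$ is a smooth map from $\mathcal O$ to $C^1[1,2]$, with bounded derivatives of every order.

Regard $w_+$ and $w$ as continuous functions of $\eta\in[2,3]$ with values in $C^1[1,2]$. They satisfy
$$2w=w_+-w_+|_{\xi=2}+\int_2^\xi H\,d\xi',\qquad\partial_\eta w_+=H=\frac ar(w_+-w)+\frac\delta2w^p.$$
By the implicit function theorem, the first equation expresses $w$ locally as a smooth function of $(\eta,w_+)$. The second is then a smooth ODE in $C^1[1,2]$. Therefore $g=w_-(1,\cdot)$ is smooth, with bounds independent of $\delta$.

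*The data are smooth.* On each of the rectangles $\{\xi\le1\}$ and $\{\eta\le1\}$, we have $w\ge\frac14$. On each, the first two integral equations form a closed Goursat problem with smooth data and smooth nonlinearity. The derivatives $\partial_\eta w_+$ and $\partial_\xi w_-$ equal $H$. The other two first derivatives solve linear ODEs whose coefficients are as regular as $w_\pm$. By induction, $w_\pm$ are smooth on these rectangles, uniformly in $\delta$.

Every point of $t=0$ has $\xi<1$ or $\eta<1$. So the data on $T-6\le r\le T+2$ are uniformly smooth, with $v_t\ge\frac14$. Extend them to radial compactly supported data, keeping $v_t\ge\frac18$ on $r\le T+2$. ∎

### 5.2. A functional with a sign

From now on $p\notin2\mathbb N$. Away from the origin, the Fourier transform of $|y|^p$ is then a nonzero real multiple of $|\xi|^{-p-1}$. Define a real even function $\psi$ by $\hat\psi(\xi)=c_p|\xi|^{p+1}e^{-\xi^2}$.

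The dyadic frequency decomposition of $\psi$ converges in $L^1(\langle y\rangle^b\,dy)$ for every $b<p+1$. Hence $\psi$ lies in these spaces, and its moments of order less than $p+1$ vanish. Summing over the same decomposition, we can choose $c_p$ so that
$$\int|y-z|^p\psi(y)\,dy=e^{-z^2/4}>0\qquad(z\in\mathbb R).\tag{14}$$
Put $\Psi(y)=\int_{-\infty}^y\psi$. Both $\Psi$ and $y\psi$ lie in $L^1(\langle y\rangle^b\,dy)$ for $b<p$, and their moments of order at most $k$ vanish.

**Lemma 8.** *Let $\max(k,p-\alpha)<\sigma<p$. Let $z(\rho)$ be real, with $C^\sigma$ norm at most $K$ on $|\rho|\le\rho_0\le1$. Put $z_0=z(0)$ and $z_1=z'(0)$. Then*
$$|z|^p=|z_0+z_1\rho|^p+p|z_0|^{p-2}z_0\,z+\Pi(\rho)+O(K^p|\rho|^{p+\alpha}),$$
*where $\Pi$ is a polynomial of degree at most $p+\alpha$ with coefficients $O(K^p)$.*

*Proof.* Take $K=1$. Put $f(y)=|y|^p$, $L=z_0+z_1\rho$ and $e=z-L$. Then $e=O(|\rho|^{1+\alpha})$, and $e$ is a polynomial plus a remainder $e_1=O(|\rho|^\sigma)$. Taylor's formula gives
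$$f(z)=f(L)+\sum_{j=1}^k\frac{f^{(j)}(L)}{j!}e^j+O(|e|^p).$$
Replace $f^{(j)}(L(\rho))$ by its Taylor polynomial of degree $k-j$ in $\rho$. The resulting error is $O(|\rho|^{p-j}|e|^j)=O(|\rho|^{p+\alpha})$.

The sum is now a polynomial, plus $f'(z_0)e_1$, plus $O(|\rho|^{\sigma+1})$. Finally, $z-e_1$ is a polynomial, $\sigma+1\ge p+\alpha$, and monomials of degree above $p+\alpha$ can be absorbed in the error. ∎

### 5.3. Focusing

**Proposition 9.** *Let $1\le q\le\infty$, $q>p-1$ and $p<a-\frac1q$. Put $B_t=\{|x|<T+1-t\}$. For the data of Lemma 7, equation (13) has no finite-energy solution in $\{0\le t\le T,\ x\in B_t\}$ with*
$$M(t):=\|w(t)\|_{L^\infty(B_t)}\in L^q(0,T).$$

*Proof.* Suppose there is one. By local uniqueness it is radial, and it agrees with the solution of Lemma 7 near the segment described there. Put $\tau=T-t$.

Let $\max(k,p-\alpha)<\sigma<p$; we fix $\sigma$ in Step 3. Constants may depend on $\sigma$, $\delta$ and the solution, but not on the small parameter $h$ below. The letter $\kappa$ denotes exponents depending only on $d$ and $p$.

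*Step 1: regularity.* Put $s=\sigma+\frac12$, so that $s<p+\frac12$ and $s<\frac d2$. The balls $B_t$ have extension operators that are uniformly bounded on $L^2$, $H^s$ and $L^\infty$. Let $e(t)$ be the restriction norm of $\partial v(t)$ on $B_t$ associated with $\|\cdot\|_{(\mu)}$. Duhamel's formula, finite propagation speed and (7) give
$$e(t)\le C+C\int_0^tM^{p-1}e\,dt'.$$
Apply Gronwall's inequality and let $\mu\to\infty$. We obtain
$$\|\partial v(t)\|_{H^s(B_t)}\lesssim1,\qquad\||w(t)|^p\|_{H^s(B_t)}\lesssim M(t)^{p-1}.$$

Let $f\in H^s(\mathbb R^d)$, and let $\tilde f(r)$ be $r^a$ times the spherical mean of $f$ or of $x_jf/|x|$. Then
$$\|\tilde f(\lambda\,\cdot)\|_{C^\sigma[1/2,2]}\lesssim\lambda^\sigma\|f\|_{\dot H^s}\qquad(\lambda>0).\tag{15}$$
For $\lambda=1$, use $\dot H^s\subset H^s_{\rm loc}$ and one-dimensional Sobolev embedding. The general case follows by scaling.

Let $\chi=\chi(r-\tau)$ be a smooth cutoff, equal to $1$ for $r-\tau\le\frac12$ and to $0$ for $r-\tau\ge\frac34$. Define
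$$P=\chi r^aw_+,\qquad Q=\chi r^aw_-,\qquad W=\chi r^aw,\qquad N=\delta\chi r^a|w|^p,\qquad E=2\chi'r^aw_-,$$
all extended by zero to $r<0$. Then
$$(\partial_t-\partial_r)P=N-\frac arQ,\qquad(\partial_t+\partial_r)Q=N+\frac arP+E.\tag{16}$$
There is no boundary term at $r=0$, since $P,Q=O(r^\sigma)$.

Let $[f]$ be the least $K$ such that $f(\tau+\rho)$ differs from its degree-$k$ Taylor polynomial at $\rho=0$ by at most $K|\rho|^\sigma$ for all real $\rho$. Treating $|\rho|\le\tau/2$ and $|\rho|>\tau/2$ separately, (15) gives
$$[P]+[Q]+[E]\lesssim1,\qquad[P/r]+[Q/r]\lesssim\tau^{-1},\qquad[N]\lesssim M^{p-1}.\tag{17}$$

*Step 2: transport.* Define
$$\ell(f)=\int f(t,\tau+hy)\psi(y)\,dy,\qquad A=\ell(P),\qquad B=\ell(Q),$$
$$\Gamma=\frac h2\int Q(t,\tau+hy)\Psi(y)\,dy.$$
By the moment conditions, the integral of $f(\tau+hy)$ against $\psi$, $y\psi$ or $\Psi$ is $O(h^\sigma[f])$. Thus $A,B=O(h^\sigma)$ and $\Gamma=O(h^{\sigma+1})$. Let a dot denote $d/dt$. The second equation of (16) and an integration by parts give
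$$\dot\Gamma=B+O\big(h^{\sigma+1}(M^{p-1}+\tau^{-1})\big).\tag{18}$$
The identity $\frac1r=\frac1\tau-\frac{r-\tau}{r\tau}$ gives $\ell(Q/r)=B/\tau+O(h^{\sigma+1}\tau^{-2})$. Hence $\tilde A=A+a\Gamma/\tau$ satisfies
$$\frac{d\tilde A}{dt}=\ell(N)+O\big(h^{\sigma+1}(\tau^{-2}+M^{p-1}\tau^{-1})\big).\tag{19}$$

*Step 3: the singularity survives.* Apply Lemma 8 to $z=r^{a/p}w=r^{a/p-a}W$, with $\rho=r-\tau$ and $\rho_0=\frac12\min(\tau,1)$. By (15), we may take $K\lesssim\tau^{-\kappa}$. Moreover, $z-\tau^{a/p-a}W$ is a polynomial plus $O(\tau^{-\kappa}|\rho|^{\sigma+1})$. With $V(t)=\frac{\delta p}2(|w|^{p-2}w)(t,\tau)$, we get
$$N=\delta|z_0+z_1\rho|^p+2VW+\Pi(\rho)+O(\tau^{-\kappa}|\rho|^{p+\alpha}),\qquad\deg\Pi\le p+\alpha.$$
After increasing $\kappa$, this holds for all real $\rho$: for $|\rho|>\rho_0$, every term satisfies the error bound separately. Since $2W=P+Q$,
$$\ell(N)=\Sigma+V(A+B)+O(\tau^{-\kappa}h^{p+\alpha}),\qquad\Sigma=\delta\int|z_0+z_1hy|^p\psi(y)\,dy.$$
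By (14), $\Sigma\ge0$ at all times. For $2\le t\le\frac52$ we have $z_0=0$ and $z_1\ne0$, so $\Sigma\gtrsim h^p$ there.

Put $J(t)=\exp(-\int_0^tV)$. Since $|V|\lesssim M^{p-1}\in L^1$, we have $J\simeq1$. By (19),
$$\frac d{dt}(J\tilde A)=J\Sigma+JVB+O\big(\tau^{-\kappa}h^{p+\alpha}(1+M^{p-1})\big).\tag{20}$$
Also $\tilde A(0)=O(h^{p+\alpha})$, because the data are smooth.

Let $0<\tau_1<1$. By (15) and (16), $w(t,T-t)$ is Lipschitz on $[0,T-\tau_1]$, with norm $O(\tau_1^{-\kappa})$. So $JV$ is Hölder continuous there with exponent $2\alpha$ and norm $O(\tau_1^{-\kappa})$. Mollification at scale $h$ gives $JV=V_1+V_2$, with
$$|V_2|\lesssim\tau_1^{-\kappa}h^{2\alpha},\qquad|V_1|\lesssim\tau_1^{-\kappa},\qquad|\dot V_1|\lesssim\tau_1^{-\kappa}h^{2\alpha-1}.$$
Estimate $\int V_2B$ directly. For $\int V_1B$, use (18) and integrate by parts. Both are $O(\tau_1^{-\kappa}h^{\sigma+2\alpha})$, and $\sigma+2\alpha>p+\alpha$. Integrating (20) yields
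$$\tilde A(T-\tau_1)\ge ch^p-C\tau_1^{-\kappa}h^{p+\alpha}.\tag{21}$$

Choose $\gamma\in(0,\frac12)$ with $\gamma\kappa<\alpha$ and $(1-\gamma)(a-\frac1q)>p$. This choice does not depend on $\sigma$. Now fix $\sigma$ so that
$$p-\sigma<\gamma\Big(1-\frac{p-1}q\Big).$$
For small $h$, (21) gives $\tilde A\gtrsim h^p$ at $\tau=h^\gamma$.

*Step 4: approaching the vertex.* Put $\tau_2=h^{1-\gamma}$. By (17), (19) and Hölder's inequality, the variation of $\tilde A$ over $\tau_2\le\tau\le h^\gamma$ is at most
$$Ch^\sigma\big(h^{\gamma(1-(p-1)/q)}+h^\gamma\big)=o(h^p).$$
On this range, $\Gamma/\tau=O(h^{\sigma+\gamma})=o(h^p)$. Thus $A\gtrsim h^p$ for $\tau_2\le\tau\le2\tau_2$. By (18), the average of $B$ over this interval is $O(h^{\sigma+\gamma})=o(h^p)$. So the average of $A+B$ is $\gtrsim h^p$.

On the other hand, $A+B=2\ell(W)$. Use $|W|\lesssim\tau^aM$ for $r\le2\tau$, and $|W|\lesssim r^\sigma$ for $r>2\tau$. Since $|y|^{\sigma+1}\psi\in L^1$,
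$$|A+B|\lesssim\tau^aM+h^{\sigma+1}/\tau.$$
The average of the right side is $O(\tau_2^{a-1/q}+h^{\sigma+\gamma})=o(h^p)$. This is a contradiction. ∎

### 5.4. Conclusion of the proofs

**Theorem 3(3).** Apply Proposition 9 with $d=n$ and $q=\infty$. The data $\delta^{1/(p-1)}(f_\delta,g_\delta)$ tend to zero in $C_c^\infty$. A solution with locally bounded $v_t$ has a locally bounded source term, and hence finite local energy.

**Theorem 3(2) for $p\ge\frac{n-2}2$.** In this case $n\ge9$, $p>3$ and $p+\frac1{p-1}<\frac{n-1}2$. With $d=n$, every $q>p-1$ satisfies the hypotheses of Proposition 9. Use the same data.

**Theorem 3(2) for $p<\frac{n-2}2$.** We tilt a solution in dimension $d=n-1$, so that it focuses throughout an interval of times. Note that $p<a$. Write $x=(x',x_n)$.

Since $g_\delta\ge\frac18$, the local theory for smooth nonlinearities gives a smooth solution $\varphi^0(\vartheta,x')$ of (13) on $|\vartheta|\le\vartheta_0$, $|x'|\le T+\frac74$. The time $\vartheta_0$ and all derivative bounds are independent of $\delta$. Fix a small $c>0$, with $b=(1-c^2)^{-1/2}$ satisfying $4Tbc<\vartheta_0$. Let $\varepsilon^{p-1}=\delta b^{-p}$. Then
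$$v^0(t,x)=\varepsilon\,\varphi^0\big(b(t-cx_n),x'\big)$$
solves (2) near $\{t=0,\ |x'|\le T+\frac32,\ |x_n|\le3T\}$. Cut off its Cauchy data outside this cylinder. The resulting data tend to zero in $C_c^\infty(\mathbb R^n)$ as $\delta\to0$.

Suppose they have a strong solution $v$ on $[0,T+1]$. Put
$$\Omega=\{0<t<T+1,\ |x'|<T+\tfrac32-t,\ |x_n|<3T-t\}.$$
Local uniqueness gives $v=v^0$ in $\Omega$ for small $t$. For small $\lambda>0$, the functions $v$ and $v(t+c\lambda,x',x_n+\lambda)$ therefore have the same data on a slightly smaller cylinder. Local uniqueness now gives $(c\partial_t+\partial_n)v=0$ in $\Omega$. Since $\Omega$ is convex,
$$v=\varepsilon\,\varphi\big(b(t-cx_n),x'\big)\quad\text{in }\Omega,$$
where $\varphi$ solves (13) and equals $\varphi^0$ near $\vartheta=0$.

For almost every $t$, the function $v_t(t,\cdot)$ is bounded. For each such $t$, $\varphi_\vartheta$ is bounded on the open set
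$$\{|\vartheta/b-t|<cT,\ |x'|<T+\tfrac32-t\}.$$
Finitely many of these sets cover the compact cone $\{0\le\vartheta\le T,\ |x'|\le T+1-\vartheta\}$. Thus $\varphi_\vartheta$ is bounded there, and $\varphi$ has finite energy. This contradicts Proposition 9 with $q=\infty$. ∎

**The last sentence of Theorem 1.** Take $d=n$ and the data of Lemma 7, multiplied by $\delta^{1/(p-1)}$. For small $\delta$, the solution of Theorem 1 exists on $[0,3]$ and lies in every $H^{s_1}$ with $s_1<p+\frac12$.

Repeat Steps 2 and 3 on $[0,3]$, now with $\chi$ supported in $|r-\tau|<1$. The origin is then not involved, so (17) follows from one-dimensional Sobolev embedding without the condition $p<a$. We obtain $A(3)\gtrsim h^p$.

If $u(3)\in H^{p+1/2}$, then $P(3,\cdot)\in H^{p+1/2}(\mathbb R)$, and
$$|A(3)|\lesssim h^p\int|\xi|^{p+1/2}|\hat P(3,\xi)|\;h|\xi|^{1/2}e^{-h^2\xi^2}\,d\xi.$$
The function $h|\xi|^{1/2}e^{-h^2\xi^2}$ tends weakly to zero in $L^2$. So $A(3)=o(h^p)$, a contradiction. ∎
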